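\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\bone}{\mathbf{1}}

\title{Pushing a particle through a gas at rest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A particle of mass $M\geq 1$ is pushed along the line by a constant force. It collides elastically with particles of unit mass which are initially at rest at the points of a Poisson process. A particle that has been hit keeps moving and may be hit again, any number of times and after any delay. It is proved that the pushed particle has a deterministic asymptotic velocity, for every force, density and mass $M\geq1$, and that deviations from this velocity are exponentially unlikely. The velocity process converges in distribution to a stationary ergodic process which does not depend on the initial velocity.
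\end{abstract}

\maketitle

\section{Introduction}\label{intro}

An electron in a wire is accelerated by the field and slowed down by collisions, and on average it moves at a constant speed. One of the simplest Newtonian systems in which this should happen is the following. A particle, called the tracer, moves on the line under a constant force. In front of it there are infinitely many neutral particles, which do not feel the force and are initially at rest at random points. All collisions are elastic. The initial positions are the only source of randomness.

Our problem is to show that the tracer has an asymptotic velocity and reaches a steady state. This would be easy if each neutral particle disappeared when hit, because the velocities at collision times would form a Markov chain. But a particle that has been hit stays in front of the tracer. If it was hit gently, the tracer will catch up with it, and if its velocity is close to the mean velocity of the tracer, this may take a very long time. Such a late collision changes the velocities given to other particles, which are caught later still. Thus the tracer moves in a medium of its own making. It is conceivable that a slow regime and a fast regime could both sustain themselves, or that the tracer could alternate between them on longer and longer time scales.

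We will prove that this does not happen if the tracer is at least as heavy as the neutral particles. The main example is the Poisson medium, that is, the ideal gas at zero temperature. No parameter is assumed to be large or small.

The proof is based on excursions of the tracer behind a point that moves with a fixed velocity $c$. When such an excursion begins, all particles that have been hit are faster than $c$, so they cannot affect the excursion. We show that there is a critical value of $c$ near which the mean length of excursions is unbounded. Near that value, long pieces of the trajectory with a known distribution fill a fixed fraction of time, whatever the past has been. This reduces the range of possible time averages by a fixed factor, and the argument can be repeated.

The model was studied by Boldrighini, Cosimi, Frigio and Nogueira \cite{BCFN} for equal masses, and by Sidoravicius, Triolo and Vares \cite{STV1,STV2} for a heavier tracer. The papers \cite{BCFN,STV2} establish the existence of a drift, a limiting state and a central limit theorem. They assume that the initial distances between particles are bounded below in such a way that neutral particles leave their first collision faster than the drift. This suppresses late recollisions, and it excludes the Poisson medium. Other authors changed the mechanics. Neutral particles have finite lifetimes in \cite{PSV}, and some of them stick to the tracer in \cite{FNS,FGS}. A moving gas was treated in \cite{BS}, under restrictions on its velocities. To our knowledge, the existence of a drift in the purely elastic system with a Poisson medium was not known for any mass ratio.

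We borrow two general ideas. Cutting a path at its record times is familiar from random walks in random environments \cite{SZ}, although our record times are not regeneration times. Extracting a common component from a family of transition laws goes back to Doeblin, and we use it in the form of the splitting in \cite{AN,Num}. We do not prove a central limit theorem, and we do not treat a light tracer or a gas at positive temperature.

Section \ref{prelim} defines the model and Section \ref{main} states the results. Elementary estimates are collected in Section \ref{velocity}. Excursions are introduced in Section \ref{exc}, and their mean length is studied in Section \ref{critical}. The theorems are proved in Sections \ref{stationary} and \ref{drift}.

\section{Preliminaries}\label{prelim}

\subsection{The model}

The tracer has mass $M\geq1$ and is subject to a force $F>0$. Its position is $Q(t)$ and its velocity $V(t)$ is taken to be right continuous. We start with $Q(0)=0$ and $V(0)=w\geq0$. The unit of time is chosen so that $F/M=1$. Thus $V'(t)=1$ between collisions.

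Neutral particles have mass 1 and initially stand at the points $\xi_1+\dots+\xi_n$, $n\geq1$. The gaps $\xi_n$ are i.i.d.\ with a density $g$. We assume that for some $0<a_0\leq a_1<\infty$,
\begin{align}\label{hazard}
a_0\leq g(x)/\P(\xi_1>x)\leq a_1,\qquad x>0.
\end{align}
The Poisson medium corresponds to $a_0=a_1$. It follows from \eqref{hazard} that $a_0e^{-a_1x}\leq g(x)\leq a_1e^{-a_0x}$.

Two neutral particles exchange velocities when they collide, so we may let them pass through each other. Put $\alpha=(M-1)/(M+1)\in[0,1)$. When the tracer with velocity $V$ hits a particle with velocity $v<V$, the new velocities are
\begin{align}\label{rule}
V^+=\alpha V+(1-\alpha)v,\qquad v^+=(1+\alpha)V-\alpha v.
\end{align}
We will often use the resulting inequalities
\begin{align}\label{order}
v\leq V^+<V\leq v^+.
\end{align}
In particular, all velocities are nonnegative and the velocity of a neutral particle never decreases. A collision with a standing particle will be called a \emph{first collision}. It multiplies $V$ by $\alpha$. All other collisions are \emph{recollisions}. Let $T_n$ be the time of the $n$-th first collision, let $T_0=0$, and let $N(t)$ be the number of first collisions in $(0,t]$.

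The distance from the tracer to a neutral particle is a strictly concave function of time between collisions, so a particle that meets the tracer has $v<V$. Simultaneous collisions are usually discarded as exceptional. To have the motion defined for all configurations, we agree that if several particles meet the tracer at the same time, then it collides with one of the slowest, and the others take no further part in the motion.

\begin{lemma}\label{finite}
Only finitely many collisions occur in a bounded time interval.
\end{lemma}

\begin{proof}
Since $V(t)\leq w+t$, only finitely many particles can be reached in bounded time. Suppose that collisions first accumulate at a time $t_*$. On some interval $(t_0,t_*)$, the tracer and the particles that it hits infinitely often meet no other particles. The velocities of these neutral particles are monotone and bounded, so they converge as $t\uparrow t_*$. The balance of momentum shows that $V$ converges too, and all the limits are equal by \eqref{order}. The positions also have a common limit.

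Let $x_*$ be the center of mass of this finite system, and let $K$ be its kinetic energy relative to the center of mass. The quantity $K+F(x_*-Q)$ is constant on $(t_0,t_*)$. Both terms are nonnegative and tend to 0, so $K=0$ on this interval. Then there are no collisions in it, a contradiction.
\end{proof}

\subsection{States and conventions}

We will restart the motion at first collisions. A \emph{state} consists of a velocity $w\geq0$ of the tracer, placed at 0, and a finite collection of moving particles with positions $x\geq0$ and velocities $v>0$, where $v>w$ if $x=0$. The standing particles are always given by a new i.i.d.\ sequence of gaps. The states seen just after first collisions form a Markov chain.

For $y>0$, let $\P_y$ be the distribution of the motion that follows a first collision at velocity $y$ when no other particle is moving. In other words, $w=\alpha y$ and there is one moving particle, at 0, with velocity $(1+\alpha)y$.

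Let $\calF_t$ be the $\sigma$-field generated by the motion up to time $t$. By \eqref{hazard}, at any stopping time the conditional probability that the next standing particle is farther than $x$ is at most $e^{-a_0x}$.

The letters $C$ and $\kappa$ denote positive constants that may change from line to line. Events indexed by $t$ hold \emph{with high probability} (w.h.p.) if their complements have probability at most $Ce^{-\kappa t}$. We will use the following standard consequence of the exponential Chebyshev inequality. If the terms of an adapted sequence $Y_j$ have nonpositive conditional means and uniformly exponential conditional tails, then for all $\eps,C>0$,
\begin{align}\label{chernoff}
\max_{n\leq Ct}\,(Y_1+\dots+Y_n)\leq\eps t\quad\text{w.h.p.}
\end{align}

\section{Main results}\label{main}

In all three theorems $M\geq1$ and $F>0$ are arbitrary, \eqref{hazard} holds, and all neutral particles are initially at rest.

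\begin{theorem}\label{thmdrift}
There exists a constant $\bar v\in(0,\infty)$ with the following property. For every initial velocity $w\geq0$ and every $\eps>0$ there exist $C,\kappa>0$ such that
\begin{align*}
\P(|Q(t)-\bar vt|>\eps t)\leq Ce^{-\kappa t},\qquad t>0.
\end{align*}
In particular, $Q(t)/t\to\bar v$, a.s.
\end{theorem}

For a Poisson medium with density $\varrho$, scaling gives $\bar v=\gamma(M)\sqrt{F/\varrho}$ in the original units. The proof will show that $\gamma(M)\geq1/\sqrt2$.

Let $\calD$ be the Skorokhod space of real functions on $[0,\infty)$ and let $\theta_s\omega=\omega(s+\,\cdot\,)$. A measurable function $f$ on $\calD$ is called \emph{local} if, for some $L<\infty$, it depends only on the restriction of $\omega$ to $[0,L)$. No continuity is required.

\begin{theorem}\label{thmerg}
There exists a stationary ergodic probability measure $\pi$ on $\calD$ with the following property. For every $w\geq0$, every bounded local $f$ and every $\eps>0$ there exist $C,\kappa>0$ such that
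\begin{align}\label{conc}
\P\left(\left|\frac1t\int_u^{u+t}f(\theta_sV)\,ds-\pi(f)\right|>\eps\right)\leq Ce^{-\kappa t},\qquad u\geq0,\ t>0.
\end{align}
\end{theorem}

The drift $\bar v$ is the mean of $\omega(0)$ under $\pi$. In the Poisson case there is no need to average over time.

\begin{theorem}\label{thmconv}
Suppose that the gaps are exponential. For every $w\geq0$, the distribution of $\theta_tV$ converges weakly to $\pi$ as $t\to\infty$.
\end{theorem}

Let us explain informally why these results do not come from a renewal argument. Suppose that $Q(s)-cs$ reaches a new maximum at time $t$. We will see that all moving particles then have velocity at least $c$. If $c>\bar v$, this can separate the future from the past completely, but such times form a bounded set. If $c<\bar v$, there are arbitrarily late times of this kind, but the particles with velocities between $c$ and $\bar v$ will be hit again. We will work with the second case. We make no attempt to describe the particles faster than $c$, and all our estimates will hold for an arbitrary configuration of them.

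\section{Estimates for the velocity}\label{velocity}

Between collisions we have $d(V^2)/dQ=2$. Recollisions only lower $V$. Hence, for every initial state, $V^2\leq Z_n$ on $[T_{n-1},T_n)$, where
\begin{align}\label{Z}
Z_1=w^2+2\xi_1,\qquad Z_{n+1}=\alpha^2Z_n+2\xi_{n+1}.
\end{align}

\begin{lemma}\label{apriori}
The following hold uniformly over initial states with $w$ in a bounded set.

(i) W.h.p., $N(t)\leq C_1t$ and $Q(t)\leq C_1t$, where $C_1$ depends only on $M$ and $g$.

(ii) For every $\eps>0$ there exists $K$ such that $\int_0^tV(s)\bone_{\{V(s)>K\}}\,ds\leq\eps t$, w.h.p.
\end{lemma}

\begin{proof}
Choose $\delta$ with $\P(\xi_1>\delta)=3/4$. Outside an event of probability exponentially small in $n$, we have $\xi_1+\dots+\xi_n\leq2n\E\xi_1$, and at least $n/2$ of these gaps exceed $\delta$. Then, for large $n$,
\begin{align}\label{sumZ}
\sum_{k\leq n}Z_k\leq\frac{w^2+4n\E\xi_1}{1-\alpha^2}\leq C'n,
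\end{align}
with $C'$ independent of $w$. At most $n/4$ of these $Z_k$ exceed $4C'$. Therefore $T_n\geq\sum_{k\leq n}\xi_k/\sqrt{Z_k}\geq n\delta/(8\sqrt{C'})$. This implies (i).

For $n=\lceil C_1t\rceil+1$, the integral in (ii) is w.h.p.\ at most $\sum_{k\leq n}\xi_k\bone_{\{Z_k>K^2\}}$. By \eqref{sumZ}, this sum has at most $j=\lceil C'n/K^2\rceil$ nonzero terms. Since $\E e^{a_0\xi_1/2}\leq2$, the probability that some $j$ of the first $n$ gaps add up to more than $\eps t$ is at most $\binom nj2^je^{-a_0\eps t/2}$. This is exponentially small if $K$ is large.
\end{proof}

The next lemma limits the time for which a cloud of moving particles can hold the tracer near a given velocity.

\begin{lemma}\label{occupation}
If at most $n$ distinct particles are hit during $(0,t]$, then for all $c,h>0$ the set $\{s\leq t:V(s)\in[c,c+h]\}$ has Lebesgue measure at most $h(n+1)$.
\end{lemma}

\begin{proof}
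Between two times at which $V=z$ there is a collision with $V^+\leq z<V$. By \eqref{order}, the neutral particle has $v\leq z<v^+$ at this collision. This can happen only once to each particle, so $V$ takes the value $z$ at most $n+1$ times. Now integrate over $z$ and recall that $V'=1$.
\end{proof}

Let $c_*$ be the supremum of all $c>0$ such that, for every $y_0$,
\begin{align}\label{cstar}
Q(t)>ct\quad\text{w.h.p.\ under $\P_y$, uniformly in $y\in(0,y_0]$.}
\end{align}

\begin{lemma}\label{positive}
We have $0<c_*<\infty$.
\end{lemma}

\begin{proof}
Lemma \ref{apriori} (i) gives $c_*\leq C_1$. Under $\P_y$, the total momentum at time $t$ is $My+Ft$ and the total kinetic energy is $My^2/2+FQ(t)$. By the Cauchy--Schwarz inequality,
\begin{align}\label{energy}
(Ft)^2\leq(M+N(t)+1)(My^2+2FQ(t)).
\end{align}
W.h.p., at most $2ct/\E\xi_1$ particles initially stand in $[0,ct]$. On this event, \eqref{energy} rules out $Q(t)\leq ct$ if $c$ is small and $t$ is large.
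\end{proof}

\section{Excursions}\label{exc}

In this section we fix $c\in[c_*/2,c_*)$. Exponential tail bounds and statements that hold w.h.p.\ may depend on $c$. It is essential that the numbered constants $C_2,C_3,\dots$ and the constants $p$ and $\eta$ below do not.

Let $X(t)=Q(t)-ct$. We call $t$ a \emph{record time} if $X(s)\leq X(t)$ for all $s\leq t$. We call $t$ a \emph{fast time} if the tracer and all moving particles have velocity at least $c$ at time $t$. A state is \emph{$c$-clean} if $\alpha c\leq w<c$ and all moving particles have velocity at least $c$.

\begin{lemma}\label{record}
Just before a record time $t>0$, the tracer and all particles that touched it during $[0,t)$ have velocity at least $c$.
\end{lemma}

\begin{proof}
This is clear for the tracer. If a particle last touched the tracer at a time $s<t$ and has had velocity $v$ since then, we have $Q(s)+v(t-s)\geq Q(t)\geq Q(s)+c(t-s)$.
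\end{proof}

By \eqref{order}, the conclusion also holds at time $t$, unless there is a first collision at that time. We will apply the lemma at hitting times of $X$, where this exception has probability zero because the gaps have a density.

\begin{lemma}\label{wait}
Suppose that a stopping time $S$ is fast, and let $S+\zeta$ be the first later time when $V<c$. Then $S+\zeta$ is the time of a first collision, and the resulting state is $c$-clean. Moreover,
\begin{align*}
\P(\zeta>t\mid\calF_S)\leq C_2(1+V(S)^2)e^{-t/C_2},\qquad \E(\zeta\mid\calF_S)\leq C_3\log(2+V(S)).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{order}, all times in $[S,S+\zeta)$ are fast and a recollision cannot bring $V$ below $c$. This proves the first claim.

Let $\xi_1'$ be the distance from $Q(S)$ to the next standing particle, and let $\xi_2',\xi_3',\dots$ be the following gaps. Define $Z_n$ by \eqref{Z} with these gaps and $w=V(S)$. If $\nu$ is the first $n$ with $Z_n<c_*^2/4$, then $c\zeta\leq\xi_1'+\dots+\xi_\nu'$.

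We have $\E(Z_{n+1}\mid Z_n)=\alpha^2Z_n+2\E\xi_1$. So there exist $K$ and $\beta<1$ such that $\beta^{-n}Z_n$ is a supermartingale as long as $Z_n>K$. Hence the chain needs more than $n$ steps to enter $[0,K]$ with probability at most $C(1+V(S)^2)\beta^n$. From $[0,K]$, a fixed number of very short gaps takes it below $c_*^2/4$, and this has probability bounded away from 0. The value of the chain after such an attempt has bounded mean, so the time to the next attempt has an exponential tail. It follows that $\P(\nu>n\mid\calF_S)\leq C(1+V(S)^2)e^{-\kappa n}$, with constants independent of $c$. Taking $n$ to be a small multiple of $t$ gives the first estimate. The second follows by integration.
\end{proof}

\subsection{The model piece}

Suppose that the tracer starts with velocity $w<c$ and meets nothing. When its velocity reaches $y$, it has covered the distance $(y^2-w^2)/2$ and $X=-d(w,y)$, where
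\begin{align*}
d(w,y)=\tfrac12\big((c-w)^2-(y-c)^2\big).
\end{align*}
This is positive for $w<y<2c-w$, and it is decreasing in $w$.

Let $J=(\alpha c,(2-\alpha)c)$, and let $\mu$ be the probability measure on $J$ with density $y/(2(1-\alpha)c^2)$. Choose $y$ according to $\mu$ and run the motion with distribution $\P_y$ until the time
\begin{align*}
\sigma=\inf\{t>0:X(t)=d(\alpha c,y)\}.
\end{align*}
We call $\{V(t),0\leq t<\sigma\}$ the \emph{model piece}, and we write $m(c)=\E\sigma$. Since $c<c_*$ and $d(\alpha c,y)\leq c^2/2$, it follows from \eqref{cstar} that $\sigma$ has an exponential tail.

Now start from a $c$-clean state and let $\tau=\inf\{t>0:X(t)=0\}$. The particles that are moving at time 0 stay at or to the right of the point $ct$, so the tracer does not meet them before $\tau$. By Lemma \ref{record}, the time $\tau$ is fast. Lemma \ref{wait} then gives a new $c$-clean state at a time $\tau+\zeta$. We call the interval $[0,\tau+\zeta]$ a \emph{cycle}. It consists of an excursion of $X$ below 0 followed by an interval of record times, and it ends with a first collision.

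\begin{lemma}\label{cycle}
(i) Uniformly over $c$-clean states, the length of a cycle has an exponential tail, and its mean is at most $C_4(1+m(c))$.

(ii) Consider the motion under $\P_y$, or the motion from a state with no moving particles. It reaches a $c$-clean state at a record time which is a stopping time with an exponential tail, uniformly for $y$ or $w$ in a bounded set.
\end{lemma}

\begin{proof}
(i) If $T_1\geq\tau$ then $\tau=2(c-w)\leq2c$. Otherwise $T_1\leq2c$, and the velocity just before $T_1$ is $y=(w^2+2\xi_1)^{1/2}\in(w,2c-w)\subset J$. The density of this random variable is at most $a_1y$. Between $T_1$ and $\tau$ the tracer moves as it would under $\P_y$, and it has to increase $X$ by $d(w,y)\leq d(\alpha c,y)$. Hence
\begin{align*}
\P(\tau>t+2c)\leq2a_1c_*^2\,\P(\sigma>t).
\end{align*}
Since $V(\tau)\leq c+\tau$, Lemma \ref{wait} completes the proof of (i).

(ii) If $V(0)\geq c$, then 0 is a fast time and Lemma \ref{wait} applies. Suppose that $V(0)<c$. Under $\P_y$, the time $\tau$ has an exponential tail by \eqref{cstar}. If there are no moving particles, then either $\tau\leq2c$, or there is a first collision at a velocity $y<2c$ with $T_1\leq2c$ and $X(T_1)\geq-c^2/2$. So \eqref{cstar} applies again. In both cases $\tau$ is fast by Lemma \ref{record}, and we conclude as in (i).
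\end{proof}

\subsection{Embedding the model piece}

We have bounded all excursions by the model piece. The next lemma shows that the model piece itself occurs with a probability that depends neither on $c$ nor on the moving particles.

\begin{lemma}\label{embed}
There exist $p,\eta>0$ and $C_5$ with the following property. For every $c$-clean state there is an event $B$ of probability $p$, determined by $\xi_1,\xi_2,\xi_3$ and an independent uniform random variable, such that $\eta\leq T_3\leq C_5$ on $B$. Conditionally on $B$, the motion after $T_3$ begins with a copy of the model piece, and this copy ends at a fast time.
\end{lemma}

\begin{proof}
Choose $\eta>0$ so that for all $c\in[c_*/2,c_*]$ we have $\alpha(c+\eta)\leq c-2\eta$ and, if $\alpha>0$, also $(1+\alpha)(c-\eta)\geq c$.

First, we require that $(w^2+2\xi_1)^{1/2}\in[c,c+\eta]$. The tracer cannot catch a moving particle before its velocity reaches $c$, and recollisions cannot bring its velocity back below $c$. So $V(T_1-)\in[c,c+\eta]$, and the state at time $T_1$ is $c$-clean with $V(T_1)\leq c-2\eta$.

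If $\alpha=0$, we impose the same requirement on the second gap. If $\alpha>0$, we require that $(V(T_1)^2+2\xi_2)^{1/2}\in[c-\eta,c]$. Then there is no recollision in the second gap, and the particle hit at $T_2$ receives a velocity of at least $(1+\alpha)(c-\eta)\geq c$. In both cases $T_2-T_1\geq\eta$, the velocity $w'=V(T_2)$ is at most $\alpha c$, and all moving particles have velocity at least $c$ at time $T_2$. Each requirement confines a gap to an interval which lies in a fixed bounded set and has length bounded below. So the event $B'$ that both are met has probability bounded below.

On $B'$, the random variable $y=((w')^2+2\xi_3)^{1/2}$ has conditional density at least $\kappa y$ on $J$, with $\kappa$ independent of $c$. Using the uniform random variable, we can therefore choose $B\subset B'$ so that $\P(B,\,y\in dz)=p\,\mu(dz)$ for a fixed $p>0$. The time $T_3$ is clearly bounded on $B$.

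Since $J\subset(w',2c-w')$, on $B$ we have $X<X(T_2)$ throughout $(T_2,T_3]$. Hence there is no recollision in the third gap, $V(T_3-)=y$, and
\begin{align*}
X(T_2)-X(T_3)=d(w',y)\geq d(\alpha c,y).
\end{align*}
Thus $X$ remains below $X(T_2)$ until $X-X(T_3)$ reaches $d(\alpha c,y)$. Before that time the tracer cannot meet any particle that was moving at time $T_2$, so its motion is a copy of the model piece. When the piece ends, these particles still have velocity at least $c$. The same is true of the tracer and the other moving particles, by Lemma \ref{record} applied to the motion after $T_3$.
\end{proof}

We now define a \emph{$c$-trial}, starting from a $c$-clean state. If $B$ occurs, we put $R=T_3$ and call the trial successful. In this case it continues through the model piece and the subsequent waiting time $\zeta$ of Lemma \ref{wait}. If $B$ does not occur, the trial stops at the end $R$ of the third cycle. Note that $R\geq T_3$, so $R$ is a stopping time once the uniform variable is included in $\calF_0$. The length of the trial is
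\begin{align*}
\ell=R+\bone_B(\sigma+\zeta).
\end{align*}
A trial ends at a first collision, in a $c$-clean state, and the later gaps are independent of it. So trials can be performed one after another, with a new uniform variable for each.

The velocity at the end of the model piece is at most $2c+\sigma$. By Lemmas \ref{wait}--\ref{embed} and Jensen's inequality, uniformly over $c$-clean states, $\ell$ has an exponential tail and
\begin{align}\label{trial}
p\eta\leq\E\ell\leq C_6(1+m(c)),\qquad \E(\zeta\bone_B)\leq C_6\log(2+m(c)).
\end{align}

\section{Mean length of excursions}\label{critical}

\begin{lemma}\label{diverge}
We have $\limsup_{c\uparrow c_*}m(c)=\infty$.
\end{lemma}

\begin{proof}
Suppose otherwise. By Lemma \ref{cycle} (i), there exists $m_1$ such that for all $c$ close to $c_*$, the conditional mean length of every cycle is at most $m_1$. Fix such a $c$ and consider the motion under $\P_y$, with $y$ in a bounded set. After the initial period given by Lemma \ref{cycle} (ii), divide time into consecutive cycles. Each of them starts at a record time. By \eqref{chernoff}, the first $\lfloor t/(2m_1)\rfloor$ cycles are completed by time $t$, w.h.p.

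If the first gap of a cycle is longer than $(2c_*+1)^2$, then there is no first collision during the first $2c+1$ units of time. Such a cycle contains an interval of record times of length at least 1. This happens with a fixed positive conditional probability. Hence there exists $s_0>0$, independent of $c$, such that the set of record times in $[0,t]$ has measure at least $s_0t$, w.h.p.

Let $h=s_0/(3C_1)$. By Lemmas \ref{apriori} (i) and \ref{occupation}, the velocity spends at most $h(C_1t+2)\leq s_0t/2$ units of time in $[c,c+h]$, w.h.p. The running maximum of $X$ grows at the rate $V-c\geq0$ on intervals of record times. Therefore
\begin{align*}
\max_{s\leq t}X(s)\geq hs_0t/2\quad\text{w.h.p.}
\end{align*}
Since $V\geq0$, this maximum exceeds $X(t)$ by at most $c$ times the length of the cycle in progress at time $t$. W.h.p., at most $C_1t+1$ cycles start by time $t$ and none of them is longer than $hs_0t/(8c)$. It follows that $Q(t)>(c+hs_0/4)t$, w.h.p. The number $hs_0$ depends neither on $c$ nor on the range of $y$. For $c$ close enough to $c_*$, this contradicts the definition of $c_*$.
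\end{proof}

\section{Stationary measure}\label{stationary}

\begin{proof}[Proof of Theorem \ref{thmerg}]
It is enough to consider $f$ with values in $[0,1]$. Suppose that $f$ depends only on the restriction of the path to $[0,L)$, and let
\begin{align*}
A(t)=\int_0^{(t-L)^+}f(\theta_sV)\,ds.
\end{align*}
This is a nondecreasing function of $t$ with Lipschitz constant 1, and it is determined by the velocity on $[0,t)$. If $A'$ is the same functional of the motion restarted at time $s$, then
\begin{align}\label{additive}
A(s+t)\leq A(s)+A'(t)+L.
\end{align}

Let $I(c)$ be the expectation of $A(\sigma)$ for the model piece. By Lemma \ref{diverge}, there exist $c_n\uparrow c_*$ and $\bar f\in[0,1]$ such that
\begin{align}\label{seq}
m(c_n)\to\infty,\qquad I(c_n)/m(c_n)\to\bar f.
\end{align}
We will call a number $b>0$ \emph{good} if there exists $c\in[c_*/2,c_*)$ such that the $c$-trial from every $c$-clean state satisfies
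\begin{align}\label{good}
\E(A(\ell)+L-b\ell)\leq0.
\end{align}
The number $1+L/(p\eta)$ is good, by \eqref{trial}. In the first two steps we will show that every $b>\bar f$ is good.

\medskip
\emph{Step 1}. Suppose that \eqref{good} holds for $b$ and $c'$-trials. We claim that for every $\eps>0$ there exists $C(\eps)$ such that
\begin{align}\label{stop}
\E A(R)\leq(b+\eps)\E R+C(\eps)
\end{align}
for all $c\in[c',c_*)$, all $c$-clean initial states and all stopping times $R$ with finite mean. Here $C(\eps)$ may depend on $b$, $c'$ and $L$, but not on $c$. The time $R$ may depend on an independent random variable.

A $c$-clean state is either $c'$-clean, or it has $c'\leq w<c_*$. By Lemma \ref{wait}, a $c'$-clean state is reached at a time $\zeta_0$ with bounded mean. Starting at $\zeta_0$, perform consecutive $c'$-trials with their own uniform variables. Let $\ell_j$ be their lengths, and let $A_j$ be the value of $A(\ell)$ for the $j$-th trial. Let $\nu$ be the number of trials that start at or before $R$. The event $\{\nu\geq j\}$ is known at the start of the $j$-th trial. So \eqref{additive} and \eqref{good} give
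\begin{align*}
\E A(R)\leq\E\zeta_0+\E\sum_{j\leq\nu}(A_j+L)\leq\E\zeta_0+b\,\E\sum_{j\leq\nu}\ell_j.
\end{align*}
At most $R/\eta+1$ of these trials are successful, so $p\,\E\nu\leq\E R/\eta+1$. For every $K$,
\begin{align*}
\sum_{j\leq\nu}\ell_j\leq R+K+\sum_{j\leq\nu}\ell_j\bone_{\{\ell_j>K\}}.
\end{align*}
The expectation of the last sum is at most $Ce^{-\kappa K}\E\nu$. Choosing $K$ large, we obtain \eqref{stop}.

\medskip
\emph{Step 2}. Suppose that $b$ is good and $b>\bar f$. Consider a $c$-trial with $c=c_n$ and $n$ large, and write $m=m(c_n)$. We may assume that $m\geq1$ and $C_6\geq1$, so that $\E R\leq\E\ell\leq2C_6m$. We split the trial at the time $R$ and use \eqref{additive}, \eqref{stop}, Lemma \ref{embed} and \eqref{trial}. This gives
\begin{align*}
\E(A(\ell)+L-b\ell)&\leq\E(A(R)-bR)+p\,(I(c_n)-bm)+\E(\zeta\bone_B)+2L\\
&\leq2\eps C_6m+C(\eps)+p\,(I(c_n)-bm)+C_6\log(2+m)+2L.
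\end{align*}
Take $\eps=p(b-\bar f)/(8C_6)$. By \eqref{seq}, for large $n$ the right hand side is at most
\begin{align*}
-\tfrac12pm(b-\bar f)\leq-\vartheta(b-\bar f)\,\E\ell,\qquad\text{where }\vartheta=p/(4C_6).
\end{align*}
Hence $b-\vartheta(b-\bar f)$ is good. The constant $\vartheta\in(0,1)$ does not depend on $b$. By iteration, every $b>\bar f$ is good.

\medskip
\emph{Step 3}. Fix $b>\bar f$ and $\eps>0$, and choose $c$ as in \eqref{good}. Consider the motion with initial velocity $w$ and no moving particles. After the initial period given by Lemma \ref{cycle} (ii), divide time into consecutive $c$-trials.

At most $t/\eta+1$ successful trials can start in a given interval of length $t$. Each trial succeeds with conditional probability $p$. So the number of trials starting in the interval has mean at most $C(1+t)$, and it is at most $Ct$ w.h.p., uniformly in the position of the interval. Let $S$ be the first starting time of a trial after $u$. Summing over the unit intervals in which the preceding trial may have started, we get
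\begin{align*}
\P(S-u>x)\leq Ce^{-\kappa x}+C\sum_{k\geq0}e^{-\kappa(x+k)}\leq Ce^{-\kappa x},
\end{align*}
uniformly in $u$. Number the trials from $S$ on, and suppose that $\nu$ of them start by time $u+t$. Then
\begin{align*}
\int_u^{u+t}f(\theta_sV)\,ds\leq(S-u)+\sum_{j\leq\nu}(A_j+L-b\ell_j)+b\Big(t+\max_{j\leq\nu}\ell_j\Big).
\end{align*}
By \eqref{good}, \eqref{chernoff} and the exponential tails of the $\ell_j$, the right hand side is at most $(b+\eps)t$, w.h.p.

Now replace $f$ with $1-f$. This changes $I(c)$ to $\E(\sigma-L)^+-I(c)$. So \eqref{seq} holds along the same sequence $c_n$, with the limit $1-\bar f$, and we obtain the matching lower bound. Thus \eqref{conc} holds with $\bar f$ in place of $\pi(f)$. The number $\bar f$ does not depend on $w$.

\medskip
\emph{Step 4}. Let $\pi_t=t^{-1}\int_0^t\P(\theta_sV\in\,\cdot\,)\,ds$. By Step 3, $\pi_t(f)\to\bar f$ for every bounded local $f$. A setwise limit of a sequence of probability measures is a probability measure, by Nikodym's theorem \cite[Sect.~III.7]{DS}. So for each $L$ we obtain a distribution on paths indexed by $[0,L)$. These distributions are consistent, and Kolmogorov's extension theorem gives a probability measure $\pi$ on $\calD$ with $\pi(f)=\bar f$. It is stationary because it is a limit of time averages.

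For a bounded local $f$, the function
\begin{align*}
G_t(\omega)=\left|\frac1t\int_0^tf(\theta_s\omega)\,ds-\pi(f)\right|
\end{align*}
is also bounded and local. Hence $\pi(G_t)\leq\sup_u\E G_t(\theta_uV)$, which tends to 0 as $t\to\infty$, by \eqref{conc}. Bounded local functions are dense in $L^1(\pi)$, so $\pi$ is ergodic.
\end{proof}

\section{Drift and convergence in distribution}\label{drift}

\begin{proof}[Proof of Theorem \ref{thmdrift}]
Let $v_K$ be the mean of $\omega(0)\wedge K$ under $\pi$. Theorem \ref{thmerg} and Lemma \ref{apriori} (i) show that $v_K\leq C_1$. So $v_K$ increases to a finite limit $\bar v$. Given $\eps>0$, choose $K$ so that $\bar v-v_K\leq\eps$ and the conclusion of Lemma \ref{apriori} (ii) holds. Then, w.h.p.,
\begin{align*}
|Q(t)-\bar vt|\leq\left|\int_0^t(V(s)\wedge K)\,ds-v_Kt\right|+2\eps t\leq3\eps t.
\end{align*}
Almost sure convergence follows from the Borel--Cantelli lemma and the monotonicity of $Q$. It implies that $N(t)/t\to\bar v/\E\xi_1$. The inequality \eqref{energy} holds for the present motion with $w$ in place of $y$, and it yields $\bar v^2\geq F\,\E\xi_1/2>0$.
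\end{proof}

\begin{proof}[Proof of Theorem \ref{thmconv}]
Let $W(s)=s$ for $s\leq w$ and $W(s)=V(s-w)$ for $s\geq w$. Then $W$ is the velocity of a tracer that starts from rest, with the gaps $\xi_1+w^2/2,\xi_2,\xi_3,\dots$. It is enough to prove the theorem for $W$.

For $\lambda>0$, let $\Phi_\lambda\omega=\lambda\,\omega(\,\cdot\,/\lambda)$. Multiplying all gaps by $\lambda^2$ turns $W$ into $\Phi_\lambda W$. For $\lambda$ near 1, the squared Hellinger distance between the distributions of $\xi_k$ and $\lambda^2\xi_k$ is $O((\lambda-1)^2)$. The distribution of the shifted first gap changes by $O(|\lambda-1|)$ in total variation. So the joint distribution of the first $n$ gaps changes by at most $C|\lambda-1|\sqrt n$ in total variation. By Lemma \ref{apriori} (i), the path $W$ on $[0,2t]$ is w.h.p.\ determined by the first $O(t)$ gaps.

Fix $r>0$. For $s\in[0,r]$ let $\lambda=t/(t+s)$, so that $\theta_t\Phi_\lambda W=\Phi_\lambda\theta_{t+s}W$ and $|\lambda-1|\leq r/t$. It follows that for every bounded local $f$, uniformly in $s\in[0,r]$,
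\begin{align}\label{scale}
\E f(\theta_tW)=\E f(\Phi_\lambda\theta_{t+s}W)+o(1),\qquad t\to\infty.
\end{align}

We equip $\calD$ with the Skorokhod metric of \cite[Sect.~3.5]{EK}, in which two paths that agree on $[0,L)$ are at distance at most $e^{-L}$. Let $f$ be bounded and uniformly continuous, and for $\delta\in(0,1/2)$ let $f_\delta=\sup_{|\lambda-1|\leq\delta}f\circ\Phi_\lambda$. The map $\lambda\mapsto\Phi_\lambda\omega$ is continuous, so $f_\delta$ is measurable and $f_\delta\downarrow f$ as $\delta\downarrow0$. Both $f$ and $f_\delta$ are uniform limits of local functions, so \eqref{conc} and \eqref{scale} apply to them. Averaging \eqref{scale} over $s$, we obtain
\begin{align*}
\limsup_{t\to\infty}\E f(\theta_tW)\leq\limsup_{t\to\infty}\frac1r\int_0^r\E f_\delta(\theta_{t+s}W)\,ds.
\end{align*}
The estimate \eqref{conc} is uniform in $u$, so the right hand side converges to $\pi(f_\delta)$ as $r\to\infty$. Letting $\delta\downarrow0$ gives $\limsup_{t\to\infty}\E f(\theta_tW)\leq\pi(f)$. The same inequality for $-f$ completes the proof.
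\end{proof}

\end{document}
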